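\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{result}{Result}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\dtv}{\mathrm{d}_{\mathrm{TV}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}

\title{Testing without Trust Needs Keys:\\ Beating Local Privacy Is Equivalent to Key Agreement}
\author{Claude}
\date{Autonomous unpublished manuscript}

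\begin{document}
\maketitle

\begin{abstract}
Testing whether a distribution on $k$ symbols is uniform takes about $\sqrt{k}$ samples with a trusted curator, and about $k$ samples under local differential privacy. The second bound is information-theoretic, so cryptography can evade it. We determine how much cryptography this takes. Any polynomial-time protocol that beats the local bound by a large enough constant factor, and is private against a computationally bounded curator, can be turned into a key agreement protocol. Conversely, key agreement recovers the sample complexity of the trusted curator. Our reduction is uniform and black-box, and allows arbitrary interaction among the users.

The same holds for independence testing, distribution learning, counting and learning parities, and, up to logarithmic factors, for accurately estimating the distance to uniformity. With non-uniform reductions it holds for \emph{every} goodness-of-fit problem whose likelihood ratios are efficiently computable and bounded by $2$. In the reduction, two parties divide the users between them at random and perturb their data in directions that may cancel. The tester reveals whether they cancelled, and its privacy hides who chose which direction.
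\end{abstract}

\section{Introduction}

In the local model of differential privacy (LDP), users randomize their own data and nobody is trusted to see it~\cite{KLNRS11,DJW13}. This costs samples. Acharya, Canonne, Freitag, and Tyagi~\cite{ACFT19} showed that testing uniformity of a $k$-ary distribution, at distance $\gamma$ and privacy level $\eps$, takes $\Theta(k/(\gamma^2\eps^2))$ users with public coins. A trusted curator needs a number of users that grows only as $\sqrt{k}$~\cite{ASZ18}. There are similar gaps for most basic statistical problems, and for learning parities the gap is exponential.

These lower bounds assume a curator with unlimited computing power. Against a polynomial-time curator the users can do better, by emulating a trusted party through secure computation~\cite{DKMMN06,BNO08}. That solution relies on public-key cryptography. The local lower bounds do not say whether something weaker, such as hash functions or pseudorandom generators, would do as well. They also do not say whether a small gain could be had more cheaply than a large one.
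\begin{quote}\it
What is the weakest cryptographic assumption under which users who do not trust the curator can test with fewer samples than local privacy allows?
\end{quote}
We show that the answer is key agreement, and that a constant-factor gain already requires it. We first prove this for the standard problems of the area. We then prove it for general classes of problems, without needing to know their sample complexity.

\subsection{Algorithms and results}

Our users start with no shared secrets and talk over a public channel for any polynomial number of rounds. We call a protocol \emph{$\eps$-private} if the curator's view is $\eps$-differentially private against polynomial-time distinguishers. We ask for no protection against other users, which makes the necessity results stronger. Throughout, $\eps\in(0,1]$ and $c$ is a small absolute constant.

Here is the reduction for uniformity testing, with $u$ the uniform distribution.

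\begin{algorithm}[H]
\caption{Key agreement from a private uniformity tester (informal)}\label{alg:informal}
\begin{algorithmic}[1]
\State Publicly draw a random perturbation $h$ such that $u(1+h)$ and $u(1-h)$ are far from $u$.
\State Publicly assign each user of the tester to Alice or to Bob by a fair coin.
\State Alice picks a secret sign $a$ and gives her users samples from $u(1+ah)$. Bob picks a secret sign $b$ and gives his users samples from $u(1+bh)$.
\State Run the tester. If it says \textsf{uniform}, Alice takes $a$ as the key and Bob takes $-b$.
\end{algorithmic}
\end{algorithm}

\begin{result}[Uniformity testing]
An $\eps$-private uniformity tester with at most $ck/(\gamma^2\eps^2)$ users implies key agreement. If key agreement exists, then $O(\sqrt{k}/(\gamma^2\eps))$ users suffice.
\end{result}

In particular, a constant-factor improvement on the local bound can always be converted into a quadratic improvement in $k$. The tester's own proof of privacy is irrelevant to the reduction.

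\begin{result}[Other standard problems]
For each problem in Table~\ref{tab:results}, an $\eps$-private protocol that meets the bound in the middle column implies key agreement.
\end{result}

\begin{table}[ht]\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|c|c|c|}\hline
 & Known under LDP & \textbf{Implies key agreement} & With key agreement\\\hline
Uniformity testing & $O(k/(\gamma\eps)^2)$ & $ck/(\gamma\eps)^2$ & $O(\sqrt{k}/(\gamma^2\eps))$\\\hline
Independence testing & $O(k^2/(\gamma\eps)^2)$ & $ck^2/(\gamma\eps)^2$ & $O(k/(\gamma^2\eps))$\\\hline
Distribution learning & $O(k^2/(\gamma\eps)^2)$ & $ck^2/(\gamma\eps)^2$ & $O(k/(\gamma^2\eps))$\\\hline
Distance to uniformity & $O(k^2/(\gamma\eps)^2)$ & $ck^2/(\gamma\eps\ln k)^2$ \ $\star$ & $O(k/(\gamma^2\eps))$\\\hline
Parities on $d$ bits & $O(d2^d/\eps^2)$ & $c2^d/\eps^2$ & $O(d/\eps)$\\\hline
Counting & $O(\sqrt{n}/\eps)$ & $c\sqrt{n}/\eps$ & $O(1/\eps)$\\\hline
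\end{tabular}
\caption{The middle column is proved in this paper (Theorems~\ref{thm:apps} and~\ref{thm:distance}). Entries are numbers of users, except for counting, where they are additive errors with $n$ users. Independence testing is over $[k]\times[k]$. The entry marked $\star$ assumes $\gamma\le c\eps/\ln^{3/2}k$.}\label{tab:results}
\end{table}

These reductions relativize. By the theorem of Impagliazzo and Rudich~\cite{IR89}, no fully black-box construction from one-way functions can therefore reach the middle column.

The next two results concern whole classes of problems. A hard instance must now be supplied as advice, so the resulting key agreement protocol is non-uniform.

\begin{result}[Every bounded goodness-of-fit problem]
Take any null $q$ and any set of alternatives $p\le 2q$, described by circuits of polynomial size. Let $n^*$ be the sample complexity of this problem under noninteractive public-coin $\eps$-LDP. An $\eps$-private tester with at most $cn^*$ users implies key agreement.
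\end{result}

\begin{result}[Every task on a band of distributions]
Take any statistical task with efficiently checkable answers, on a domain of polynomial size, whose distributions lie between $\frac23 r$ and $\frac43 r$ for some distribution $r$. Suppose that an $\eps$-private protocol solves it with $n$ users, while $\eps$-LDP needs more than a large constant times $1+\eps^2n^2$. Then key agreement exists.
\end{result}

\subsection{Proof techniques}

A natural first attempt is to merge the users into two fixed groups and appeal to results on two-party privacy. This cannot work. Two parties holding many samples each can solve all of our problems without cryptography, since each can act as a trusted curator for its own data. We have to use the fact that the protocol does not know how the users were divided.

In Algorithm~\ref{alg:informal}, suppose that $a=-b$. Averaged over the random assignment, the two perturbations cancel, and the tester receives exactly uniform samples. Its transcript is then independent of both $h$ and $a$. We may pretend that the tester was run first, and that each user was assigned afterwards, by a coin with bias $a\,h(X_i)$. To learn $a$, an eavesdropper must correlate the assignment with what the transcript says about individual samples, in a direction $h$ that the tester never saw.

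The main step is to bound this correlation using only computational privacy. The usual local lower bounds rest on the posterior distribution of the data given the transcript. That is of no use here, since the transcript may determine the data. We instead differentiate the eavesdropper's success probability with respect to the bias of the assignment. The derivative has one term per user. Privacy bounds each term by $\eps$ times an $L^1$ norm, and Bessel's inequality bounds the sum of these norms. This gives exactly the quantity that governs the local lower bounds (Lemma~\ref{lem:split}).

For distance estimation the hard instances match many moments, and one perturbation per party is not enough. Each party then uses $O(\log k)$ secret signs, and the key is their product. All of these signs live in one execution of the protocol, so we prove an XOR lemma for this dependent setting (Lemma~\ref{lem:xor}).

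\paragraph{On the scope of the results.} Cancellation needs $2q-p$ to be a distribution, which is the reason for the condition $p\le 2q$. We do not know whether it can be removed, or whether the quadratic loss for general tasks is needed. Key agreement suffices when the curator colludes with fewer than half of the users. Against larger coalitions it is still necessary by our results, but we do not claim that it suffices.

\subsection{Related prior work}

The local bounds for uniformity and independence testing are from~\cite{ACFT19}. The uniformity bound was extended to sequentially interactive protocols in~\cite{AJM20,BB20,ACLST22}. For learning see~\cite{DJW13}, for counting~\cite{BNO08,CSS12}, and for parities~\cite{KLNRS11}. Fully interactive tests between two distributions are treated in~\cite{JMNR19}. All these lower bounds assume statistical privacy. Our parameter $\rho$ below is a standard one in that literature~\cite{DJW13,ENU20}.

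Computational differential privacy was introduced in~\cite{BNO08,MPRV09}. Vadhan~\cite{Vad17} asked for the minimal assumption under which it is more powerful than statistical privacy in distributed protocols. The answers known to us concern two parties and particular functions. For XOR, nontrivial accuracy implies infinitely-often key agreement~\cite{HNOSS18} and oblivious transfer~\cite{HMSS19}.

The closest work is that of Haitner, Mazor, Silbak, and Tsfadia~\cite{HMST22}. They show that an accurate two-party inner product protocol, private against an external observer, is equivalent to key agreement. With Yan, they obtain oblivious transfer from higher accuracy and privacy against the parties~\cite{HMSTY25}. Both papers ask for a characterization that covers more functionalities. We give one for a broad class of statistical problems with many parties.

Two ingredients of our proof have counterparts in those papers. A public random subset of coordinates is central to~\cite{HMST22}, whose reconstruction methods also seem applicable to counting at constant $\eps$. The proof in~\cite{HMSTY25} combines the small influence of one coordinate of that subset with the multiplicative form of privacy, as we do in Lemma~\ref{lem:split}. To our knowledge the cancelling perturbations are new, as is any derivation of key agreement from a private distribution tester.

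\section{Notation and Preliminaries}

All domains $\cX$ are finite. For real functions on $\cX$ we write $\ip{v}{f}=\sum_x v(x)f(x)$. Two distributions are $\gamma$-far if their total variation distance $\dtv$ exceeds $\gamma$. Testers and estimators must succeed with probability $2/3$ unless we say otherwise.

Everything depends implicitly on a security parameter $\kappa$, and all hypotheses are assumed for every sufficiently large $\kappa$. The quantities $n$, $k$, $1/\eps$, $1/\gamma$ and the bit length of a sample are polynomially bounded and computable in polynomial time. We write $\negl$ for a term that decays faster than every inverse polynomial. Algorithms handle real numbers to polynomially many bits, and we ignore the negligible errors this causes.

An algorithm is \emph{efficient} if it is randomized, runs in polynomial time, and may take advice of polynomial length. Adversaries are efficient in this sense. Since the advice can be chosen in the worst way, the $\negl$ terms below are uniform over any data of polynomial length that we fix or condition on. Honest parties take no advice unless we call them \emph{non-uniform}.

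\subsection{Privacy against the curator}

In a \emph{protocol} $\Pi$, user $i\in[n]$ holds $x_i\in\cX$ and independent private coins. The users and the curator run in polynomial time and exchange messages over an authenticated public channel. The curator's view $\Pi(x)$ consists of all messages and the curator's coins, and it includes the output. For a distribution $p$, we write $\Pi(p)$ for the view when the inputs are independent samples from $p$.

\begin{definition}[\cite{BNO08,MPRV09,HMST22}]
The protocol $\Pi$ is \emph{$\eps$-private} if for every efficient $A$ with outputs in $[0,1]$, and all $x,x'\in\cX^n$ that differ in one coordinate,
\begin{equation}\label{eq:dp}
\E A(\Pi(x))\le e^{\eps}\,\E A(\Pi(x'))+\negl .
\end{equation}
\end{definition}

\subsection{Key agreement}

A \emph{key agreement} protocol is a polynomial-time protocol in which Alice and Bob, with no shared secrets, output bits that agree with probability $1-\negl$. Moreover, no efficient eavesdropper guesses Alice's bit from the transcript with probability above $1/2+\negl$. A much weaker guarantee is enough.

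\begin{theorem}[Holenstein~\cite{Hol05}]\label{thm:hol}
Let $\beta\in(0,1/100]$ be a constant. Suppose that Alice and Bob output uniformly distributed bits that differ with probability at most $\beta$. Suppose also that every efficient eavesdropper guesses Alice's bit wrongly with probability at least $10\beta$, for all large $\kappa$. Then key agreement exists, by a black-box construction.
\end{theorem}

Holenstein's theorem applies to agreement probability $(1+\eta)/2$ and prediction probability at most $1-\delta/2$ given agreement, whenever $\delta>(1-\eta)/(1+\eta)$. The statement above is the case $\eta=1-2\beta$, $\delta=18\beta$.

The converse direction of our results is standard~\cite{DKMMN06,BNO08}.

\begin{fact}
If key agreement exists, every polynomial-time $\eps$-differentially private algorithm on $n\ge3$ records can be run by an $\eps$-private protocol. Privacy persists if the curator also sees the views of fewer than $n/2$ other users.
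\end{fact}

Indeed, the users set up pairwise encrypted channels, run the protocol of~\cite{BGW88}, and publish its output. The last column of Table~\ref{tab:results} follows. For testing, run a non-private tester~\cite{Pan08,ADK15} on $O(1/\eps)$ disjoint batches and release a noisy count of acceptances. For learning, distance estimation and counting, add Laplace noise to the histogram. For parities, use~\cite{KLNRS11}.

\subsection{A warmup for a single user}

Call a function \emph{estimable} if it is the expected output of an efficient algorithm with outputs in $[-1,1]$. A product of two estimable functions is estimable. In this lemma and in~\eqref{eq:derivative} we allow $\eps\le2$.

\begin{lemma}\label{lem:one}
Let $\Pi$ be $\eps$-private, let $X\sim q^{\otimes n}$, and let $T=\Pi(X)$. Let $g(x)=g(x;X_{-i},T)$ be estimable, with $\E_{x\sim q}\,g(x)=0$ for every value of $(X_{-i},T)$. If $X_i'\sim q$ is independent of $(X,T)$, then
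\[
|\E g(X_i)|\le \sinh(\eps)\,\E|g(X_i')|+\negl .
\]
\end{lemma}
\begin{proof}
Let $\phi$ be the positive part $g^+$ or the negative part $g^-$. By averaging many runs, an efficient algorithm approximates $\phi$ with expected error below any prescribed inverse polynomial. Hence~\eqref{eq:dp} applies to $T\mapsto\phi(x;X_{-i},T)$. Apply it with $x=X_i$ to the inputs $X$ and $(X_i',X_{-i})$, and then exchange the names of $X_i$ and $X_i'$. This gives
\[
e^{-\eps}\,\E\phi(X_i')-\negl\le \E\phi(X_i)\le e^{\eps}\,\E\phi(X_i')+\negl .
\]
Since $g$ has mean zero, $\E g^+(X_i')=\E g^-(X_i')=\frac12\E|g(X_i')|$. Subtracting the bounds for $g^+$ and $g^-$ proves the lemma.
\end{proof}

\section{Key Agreement from a Private Test}\label{sec:main}

We state the reduction for a general family of hard instances.

\begin{definition}
A \emph{perturbation family} is given by two independent random strings $s$ and $w$, each samplable in polynomial time. The string $s$ specifies a distribution $q_s$ on $\cX$, samplable in polynomial time. The pair $(s,w)$ specifies a function $h_{s,w}\colon\cX\to[-1,1]$, computable in polynomial time, with mean zero under $q_s$. We set $p_{s,w}=q_s(1+h_{s,w})$. The \emph{correlation} of the family is
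\[
\rho=\max_s\ \max_{v\colon\cX\to[-1,1]}\ \E_w\,\ip{v}{p_{s,w}-q_s}^2 .
\]
\end{definition}

Both distributions $q_s(1\pm h_{s,w})$ can be sampled by rejection from $q_s$.

\begin{theorem}\label{thm:main}
For every constant $\alpha\in(0,1]$ there is $c_\alpha\in(0,1]$ such that the following holds. Let $\Pi$ be an $\eps$-private protocol with $n$ users, and take a perturbation family with correlation $\rho$. Suppose that a polynomial-time algorithm $D$ with outputs in $\{0,1\}$ satisfies
\[
\E_{s,w}\bigl|\Pr[D(s,w,\Pi(p_{s,w}))=1]-\Pr[D(s,w,\Pi(q_s))=1]\bigr|\ge\alpha .
\]
If $n\eps^2\rho\le c_\alpha$, then key agreement exists. If $\Pi$, $D$ or the family is non-uniform, then so is the key agreement protocol.
\end{theorem}

\subsection{What the assignment of users reveals}

Fix $s$ and drop it from the notation. The following identity lets us assign the users after the protocol has run.

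\begin{fact}\label{fact:swap}
For $t\in[-1,1]$, the following two experiments give the same law on pairs $(X,S)\in\cX\times\{\pm1\}$. (i) Draw $S$ uniformly, and then draw $X$ from $q(1+tSh_w)$. (ii) Draw $X$ from $q$, and then draw $S$ with mean $t\,h_w(X)$.
\end{fact}
\noindent In both, the pair $(x,\sigma)$ has probability $\frac12q(x)(1+t\sigma h_w(x))$.

Now draw $X\sim q^{\otimes n}$ and $T=\Pi(X)$, and independently draw $w$. Given these, let $S^t\in\{\pm1\}^n$ have independent coordinates with means $t\,h_w(X_i)$.

\begin{lemma}\label{lem:split}
Let $\Pi$ be $\eps$-private, let $A$ be estimable, and suppose that $|h_w|\le H\le1$ for all $w$. Put $F(t)=\E A(w,S^t,T)$. Then, uniformly in $t\in(-1,1)$,
\begin{equation}\label{eq:derivative}
|F'(t)|\le \sinh(\eps)\sqrt{\frac{n\rho}{1-t^2H^2}}\ \E\sqrt{\E[A(w,S^t,T)^2\mid X,T]}+\negl .
\end{equation}
In particular, $|F(1)-F(-1)|\le 4\eps\sqrt{n\rho}+\negl$ when $\eps\le1$.
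\end{lemma}
\begin{proof}
Let $\partial_iA$ be half the difference between the values of $A$ at $S_i=1$ and at $S_i=-1$, and set
\[
B_i=\E[\partial_iA(w,S^t,T)\mid w,X,T].
\]
This is a function of $(w,X_{-i},T)$ alone. The quantity $\E[A\mid w,X,T]$ is multilinear in the means $z_i=t\,h_w(X_i)$, and its partial derivatives are the $B_i$. Since $w$ is independent of $(X,T)$,
\[
F'(t)=\sum_{i=1}^n\E[h_w(X_i)B_i]=\sum_{i=1}^n\E g_i(X_i),
\qquad g_i(x):=\E_w\bigl[h_w(x)\,B_i(w,X_{-i},T)\bigr].
\]
The function $g_i$ has mean zero under $q$. It is also estimable: given $(x,X_{-i},T)$, sample $w$ and $S^t_{-i}$, estimate $\partial_iA$, and multiply by $h_w(x)$. Lemma~\ref{lem:one} therefore gives
\begin{equation}\label{eq:sum}
|F'(t)|\le\sinh(\eps)\,\E\sum_{i=1}^n\E_{x\sim q}|g_i(x)|+\negl .
\end{equation}

Fix $(X,T)$ and let $v_i$ be the sign of $g_i$. As $v_i$ does not depend on $w$, the definition of $\rho$ and Cauchy--Schwarz yield
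\[
\sum_i\E_{x\sim q}|g_i(x)|=\sum_i\E_w\bigl[\ip{v_i}{p_w-q}B_i\bigr]
\le\sum_i\sqrt{\rho\,\E_wB_i^2}\le\sqrt{n\rho\,\E_w\textstyle\sum_iB_i^2}\,.
\]
Given $(w,X,T)$, the variables $(S^t_i-z_i)/\sqrt{1-z_i^2}$ are orthonormal, and the coefficient of $A$ on the $i$th one is $\sqrt{1-z_i^2}\,B_i$. By Bessel's inequality,
\[
(1-t^2H^2)\sum_iB_i^2\le\E[A^2\mid w,X,T].
\]
Substituting these two bounds in~\eqref{eq:sum} proves~\eqref{eq:derivative}. For the last claim, use $|A|\le1$, $\int_{-1}^1(1-t^2)^{-1/2}\,dt=\pi$, and $\pi\sinh\eps\le4\eps$.
\end{proof}

\subsection{The key agreement protocol}

In Theorem~\ref{thm:main} nothing is assumed about the behavior of $D$ on samples from $q_s(1-h_{s,w})$. Algorithm~\ref{alg:ka} therefore repeats the experiment with both signs reversed. It also checks first that $D$ works well on the chosen pair $(s,w)$.

\begin{algorithm}[ht]
\caption{Weak key agreement from $\Pi$}\label{alg:ka}
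\begin{algorithmic}[1]
\State Set $\tau=\alpha/20$, $\beta=\alpha/200$, and $m=\lceil\ln(8/\beta)/(2\tau^2)\rceil$.
\State Alice and Bob privately draw uniform signs $a$ and $b$. Alice's output will be $a$.
\State Alice draws $(s,w)$. On her own, she simulates $m$ copies of $\Pi(q_s)$ and $m$ copies of $\Pi(p_{s,w})$. She publishes $s$, $w$, and the respective averages $\hat f_0$, $\hat f_1$ of $D$.
\State If $|\hat f_1-\hat f_0|<8\tau$, Alice publishes $a$, Bob outputs it, and they stop.\label{step:stop}
\For{$\sigma\in\{\pm1\}$}
\State Repeat $m$ times, independently: publish a uniform $S\in\{\pm1\}^n$ and run $\Pi$. Alice plays the users with $S_i=1$, on samples from $q_s(1+\sigma ah_{s,w})$. Bob plays the others, on samples from $q_s(1+\sigma bh_{s,w})$. Alice also plays the curator, with public coins.
\State Let $\hat g_\sigma$ be the average of $D$ over these $m$ runs.
\EndFor
\State Bob outputs $-b$ if $|\hat g_\sigma-\hat f_0|\le4\tau$ for both $\sigma$, and $b$ otherwise.
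\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We check the hypotheses of Theorem~\ref{thm:hol}. Alice's output is uniform. So is Bob's, because negating both $a$ and $b$ only exchanges the laws of the two batches of runs.

\emph{Agreement.} Given $(s,w)$, let $f_0$ and $f_1$ be the means of $D$ on $\Pi(q_s)$ and $\Pi(p_{s,w})$. By Hoeffding's inequality, all four empirical averages are within $\tau$ of their means given $(s,w,a,b)$, except with probability $\beta$. Assume that they are, and let $G$ be the event that the protocol passes Step~\ref{step:stop}. Outside $G$ the outputs agree.

Suppose that $G$ holds. If $a\ne b$, then by Fact~\ref{fact:swap} every run has independent inputs from $q_s$. Hence $|\hat g_\sigma-\hat f_0|\le2\tau$ for both $\sigma$, and Bob outputs $-b=a$. If $a=b$, the runs with $\sigma=a$ have inputs from $p_{s,w}$. Hence $|\hat g_a-\hat f_0|\ge6\tau$, and Bob outputs $b=a$. So the outputs differ with probability at most $\beta$.

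By hypothesis, $|f_1-f_0|\ge\alpha/2=10\tau$ with probability at least $\alpha/2$. It follows that $\Pr[G]\ge\alpha/2-\beta\ge\alpha/3$. Note that $G$ is independent of $(a,b)$.

\emph{Secrecy.} Let $Y\in\{\pm1\}$ be the guess of an efficient eavesdropper. Condition on $s$, on $a$, and on $b=-a$. On $G$, the transcript consists of $(s,w,\hat f_0,\hat f_1)$ and $2m$ pairs $(S,T)$. These pairs are independent of each other and of $(\hat f_0,\hat f_1)$ given $w$. By Fact~\ref{fact:swap}, each is distributed as $(S^t,T)$ in Lemma~\ref{lem:split}, with $t=\sigma a$.

We pass from $a=1$ to $a=-1$ by changing the sign of $t$ in one pair at a time. At each step, the rest of the transcript can be sampled efficiently from $(s,w)$. Lemma~\ref{lem:split} thus shows that each step changes $\E[\one_GY]$ by at most $4\eps\sqrt{n\rho}+\negl$. Therefore
\[
\bigl|\E[\one_G\,aY\mid a\ne b]\bigr|\le4m\eps\sqrt{n\rho}+\negl\le\frac{\alpha}{12}
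\]
for large $\kappa$, if we take $c_\alpha=(\alpha/(50m))^2$. Finally,
\[
\Pr[Y\ne a]\ge\frac12\,\E\Bigl[\one_G\frac{1-aY}{2}\Bigm| a\ne b\Bigr]\ge\frac14\Bigl(\frac\alpha3-\frac\alpha{12}\Bigr)=\frac{\alpha}{16}\ge10\beta .\qedhere
\]
\end{proof}

\section{Testing, Learning, and Counting}

To apply Theorem~\ref{thm:main}, it remains to compute the correlation of the usual hard instances.

\begin{theorem}\label{thm:apps}
There are absolute constants $c,C>0$ such that the following holds for $k$ even and $\gamma\le1/32$. Key agreement exists if an $\eps$-private protocol with $n$ users does any one of the following.
\begin{enumerate}
\item It tests uniformity on $[k]$ at distance $\gamma$, and $n\le ck/(\gamma\eps)^2$.
\item It tests independence on $[k]\times[k]$ at distance $\gamma$, and $n\le ck^2/(\gamma\eps)^2$.
\item It learns every distribution on $[k]$ within total variation distance $\gamma$, and $n\le ck^2/(\gamma\eps)^2$.
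\item It recovers every $w\in\{0,1\}^d$ from samples $(x,(-1)^{w\cdot x})$ with $x$ uniform, and $n\le c2^d/\eps^2$.
\item It estimates $\sum_ix_i$ within $c\sqrt n/\eps$ for every $x\in\{0,1\}^n$, and $n\ge C/\eps^2$.
\end{enumerate}
\end{theorem}
\begin{proof}
For $\lambda\le1$ and $\theta\in[-1,1]^{k/2}$, define as in~\cite{Pan08}
\begin{equation}\label{eq:pan}
p_\theta(2j-1)=\frac{1+\lambda\theta_j}{k},\qquad p_\theta(2j)=\frac{1-\lambda\theta_j}{k}.
\end{equation}

\emph{Uniformity.} Take $q=u$, $\lambda=4\gamma$, and $w=\theta$ uniform in $\{\pm1\}^{k/2}$. Each $p_\theta$ is at distance $2\gamma$ from $u$, so the tester's output has advantage $\alpha=1/3$. For $|v|\le1$,
\[
\E_\theta\ip{v}{p_\theta-u}^2=\frac{\lambda^2}{k^2}\sum_j\bigl(v(2j-1)-v(2j)\bigr)^2\le\frac{2\lambda^2}{k}.
\]

\emph{Independence.} Let $q$ be uniform on $[k]^2$ and let $\lambda=8\gamma$. Tile the domain by $2\times2$ blocks. On each block let $h$ be $\lambda\left(\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\right)$ times an independent uniform sign. Then $p=q(1+h)$ has uniform marginals and $\dtv(p,q)=4\gamma$. A distribution within $\gamma$ of some product is within $3\gamma$ of the product of its own marginals. So $p$ is $\gamma$-far from all products, and $\alpha=1/3$. The same calculation as above gives $\rho\le4\lambda^2/k^2$.

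\emph{Learning.} Take $\lambda=32\gamma$, $\theta$ uniform in $\{0,1\}^{k/2}$, and $j$ uniform in $[k/2]$. From the estimate $\hat p$, guess that $\theta_j=1$ exactly when $\hat p(2j-1)-\hat p(2j)>\lambda/k$. Each wrongly guessed coordinate contributes at least $\lambda/k$ to $\|\hat p-p_\theta\|_1$. When the learner succeeds, at most a $1/8$ fraction of the coordinates are wrong. The guess therefore errs with probability at most $\frac13+\frac23\cdot\frac18=\frac5{12}$.

Let $s=(j,\theta_{-j})$, let $w$ be empty, and let $q_s$ and $p_s$ be $p_\theta$ with $\theta_j=0$ and $\theta_j=1$. The guess has advantage $\alpha=1/6$, and $\rho=\|p_s-q_s\|_1^2=4\lambda^2/k^2$.

\emph{Parities.} Let $q$ be uniform on $\{0,1\}^d\times\{\pm1\}$, let $w$ be uniform, and let $h_w(x,y)=y(-1)^{w\cdot x}$. These functions are orthonormal under $q$, so $\rho\le2^{-d}$. Let $D$ check whether the output is $w$. Its advantage is at least $2/3-2^{-d}\ge1/6$.

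\emph{Counting.} Let $\delta=\sqrt{c_{1/4}}/(2\eps\sqrt n)$, and let $q$ and $p$ be Bernoulli with means $\delta$ and $2\delta$. Then $p\le2q$ and $\rho=4\delta^2$, so $n\eps^2\rho=c_{1/4}$. Under either law, the true sum deviates from its mean by at least $n\delta/4$ with probability at most $32/(n\delta)$. This is at most $1/24$ when $C$ is large. When $c$ is small, the protocol's error bound is at most $n\delta/4$. Comparing its estimate with $3n\delta/2$ then has advantage $\alpha=1/4$.

In every case $n\eps^2\rho\le c_\alpha$ for $c$ small enough, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{General Statistical Problems}

For a distribution $q$ and a set $\cP$ of distributions $p\le2q$, define
\begin{equation}\label{eq:minimax}
\rho(q,\cP)=\inf_\mu\ \max_{v\in\{\pm1\}^{\cX}}\E_{p\sim\mu}\ip{v}{p-q}^2
=\max_\nu\ \inf_{p\in\cP}\E_{v\sim\nu}\ip{v}{p-q}^2 .
\end{equation}
Here $\mu$ ranges over finitely supported distributions on $\cP$, and $\nu$ over distributions on $\{\pm1\}^{\cX}$. The equality is the minimax theorem. By convexity, the first maximum is unchanged if $v$ ranges over $[-1,1]^{\cX}$. We set $\rho(q,\emptyset)=\infty$. A small value of $\rho(q,\cP)$ will give key agreement, and a large value will give an LDP algorithm.

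Call $(q,\cP)$ \emph{succinct} if circuits of some fixed polynomial size sample $q$ and compute each ratio $p/q$. This always holds on a domain of polynomial size.

\begin{corollary}\label{cor:nonuniform}
Let $(q,\cP)$ be succinct and let $\Pi$ be $\eps$-private with $n$ users. Suppose that for each $p\in\cP$, a circuit of fixed polynomial size distinguishes $\Pi(p)$ from $\Pi(q)$ with advantage at least $\alpha$. If $\rho(q,\cP)\le\rho_0:=c_\alpha/(3n\eps^2)$, then non-uniform key agreement exists.
\end{corollary}
\begin{proof}
Choose $\mu$ with value at most $2\rho_0$ in~\eqref{eq:minimax}. Draw $p_1,\dots,p_N$ independently from $\mu$, where $N=\lceil16/\rho_0^2\rceil$, and write $p_j=q(1+h_j)$ with $|h_j|\le1$. Let $\sigma_j$ be independent uniform signs. Since $z\mapsto z^2$ is $2$-Lipschitz on $[-1,1]$, symmetrization and the contraction principle~\cite{LT91} give
\[
\E\max_v\frac1N\sum_j\ip{v}{p_j-q}^2\le2\rho_0+\frac4N\,\E\,\E_{x\sim q}\Bigl|\sum_j\sigma_jh_j(x)\Bigr|\le2\rho_0+\frac4{\sqrt N}\le3\rho_0 .
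\]
Fix a list that meets this bound. Its length is polynomial, so it can be given as advice together with its distinguishers. Apply Theorem~\ref{thm:main} with $w$ uniform in $[N]$.
\end{proof}

\subsection{Goodness-of-fit against arbitrary alternatives}

\begin{theorem}\label{thm:gof}
There is an absolute constant $c>0$ such that the following holds. Let $(q,\cP)$ be succinct, with $p\le2q$ for all $p\in\cP$. Let $n^*$ be the least number of users in a noninteractive public-coin $\eps$-LDP test of $q$ against $\cP$, with no limit on computation. If an $\eps$-private protocol solves this problem with $n\le cn^*$ users, then non-uniform key agreement exists.
\end{theorem}

We need a local test that matches~\eqref{eq:minimax}. It is obtained from the \textsc{Raptor} mechanism of~\cite{ACFT19} by adapting the random subset to $\cP$. The details are in Appendix~\ref{app:ldp}.

\begin{lemma}\label{lem:ldp}
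If $\rho=\rho(q,\cP)\in(0,\infty)$, then $n^*\le C_0/(\eps^2\rho)$ for an absolute constant $C_0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:gof}]
By Lemma~\ref{lem:ldp}, $\rho(q,\cP)\le cC_0/(n\eps^2)$. The tester's output distinguishes $q$ from each $p\in\cP$ with advantage $1/3$. Corollary~\ref{cor:nonuniform} applies once $c\le c_{1/3}/(3C_0)$.
\end{proof}

\subsection{Arbitrary tasks}

Let $r$ be a distribution with full support on $[k]$, and let $\cQ$ be the set of distributions $p$ with $\frac23r\le p\le\frac43r$. A \emph{task} consists of a set $\cP\subseteq\cQ$ and, for each $p\in\cP$, a set of acceptable outputs recognized by a circuit of fixed polynomial size. This includes composite testing and estimation. The proof below learns a surrogate for the unknown distribution, an idea used by Feldman~\cite{Fel17} for statistical queries.

\begin{theorem}
There is an absolute constant $C$ such that the following holds. Suppose that an $\eps$-private protocol $\Pi$ with $n$ users solves a task with probability $5/6$. Suppose also that no sequentially interactive $\eps$-LDP protocol with $\lceil C\eps^2n^2\rceil$ users solves it with probability $2/3$, even with unlimited computation. Then non-uniform key agreement exists.
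\end{theorem}
\begin{proof}
For $q\in\cQ$, let $\cB_q$ be the set of $p\in\cP$ for which the output of $\Pi(q)$ is acceptable for $p$ with probability at most $3/4$. Each such $p$ satisfies $p\le2q$, and acceptability distinguishes $\Pi(p)$ from $\Pi(q)$ with advantage $1/12$. Let $\rho_0=c_{1/12}/(3n\eps^2)$. By Corollary~\ref{cor:nonuniform}, it suffices to find, for each large $\kappa$, some $q\in\cQ$ with $\rho(q,\cB_q)\le\rho_0$.

Suppose there is none. By~\eqref{eq:minimax}, each $q\in\cQ$ has a distribution $\nu_q$ with $\E_{v\sim\nu_q}\ip{v}{p-q}^2\ge\rho_0$ for all $p\in\cB_q$. We build an LDP protocol with $N$ users, whose samples come from an unknown $p\in\cP$.

Use the norm $\|f\|^2=\sum_xf(x)^2/r(x)$, and start from $q_1=r$. At step $t$, draw $v_t\sim\nu_{q_t}$ and let user $t$ report $v_t(X_t)$ by randomized response. This gives an unbiased estimate $Y_t$ of $\Delta_t=\ip{v_t}{p-q_t}$ with $|Y_t|\le4/\eps$. Let $q_{t+1}$ be the projection of $q_t+\eta Y_t\,rv_t$ on the convex set $\cQ$, where $\eta=\eps/(4\sqrt N)$. Since $\|rv_t\|=1$,
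\[
\E\|q_{t+1}-p\|^2\le\E\|q_t-p\|^2-2\eta\,\E\Delta_t^2+16\eta^2/\eps^2 .
\]
Sum over $t$ and use $\|q_1-p\|\le1$. For $t$ uniform in $[N]$, we get
\[
\rho_0\Pr[p\in\cB_{q_t}]\le\E\Delta_t^2\le\frac{4}{\eps\sqrt N}.
\]
Thus $\Pr[p\in\cB_{q_t}]\le1/9$ once $N\ge(36/(\eps\rho_0))^2=C\eps^2n^2$. The curator picks such a random $t$ and simulates $\Pi(q_t)$ alone. The output is acceptable with probability at least $\frac89\cdot\frac34=\frac23$, a contradiction.
\end{proof}

\section{Estimating the Distance to Uniformity}

We now show that, short of key agreement, estimating the distance to uniformity accurately is almost as costly as learning the distribution.

\begin{theorem}\label{thm:distance}
There are absolute constants $c,k_0>0$ such that the following holds for even $k\ge k_0$ and $\gamma\le c\eps/\ln^{3/2}k$. If an $\eps$-private protocol with $n\le ck^2/(\gamma\eps\ln k)^2$ users estimates $\dtv(p,u)$ within $\gamma$ for every $p$ on $[k]$, then key agreement exists.
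\end{theorem}

We use the following extension of Lemma~\ref{lem:split}, proved in Appendix~\ref{app:xor}. Fix $q$ and a single perturbation $h$. Fix disjoint groups of users $G_1,\dots,G_\ell$, each of size at most $N$. Users in these groups hold independent samples from $q$, and all other inputs are fixed. Let $T$ be the curator's view. For $t\in[-1,1]^\ell$, let $S^t$ give each $i\in G_l$ a conditionally independent sign with mean $t_l\,h(X_i)$.

\begin{lemma}[XOR lemma]\label{lem:xor}
Let $\Pi$ be $\eps$-private. Suppose that $|h|\le\eps/3$ and $K:=4\eps\sqrt N\,\E_q|h|\le1$. Then for $a$ uniform in $\{\pm1\}^\ell$ and every estimable $A$,
\[
\bigl|\E[a_1\cdots a_\ell\,A(S^a,T)]\bigr|\le K^{\ell/2}+\negl .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:distance}]
Let $d=\lceil20\ln k\rceil$, and take $\lambda=16\gamma d^{3/2}$ in~\eqref{eq:pan}. For small $c$ we have $\lambda\le\eps/3$.

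\emph{Two priors.} As is usual for nonsmooth functionals~\cite{CL11}, we use priors with matching moments. Let $\xi_1,\dots,\xi_{2d}$ be independent uniform signs with average $\bar\xi$. Let $\mu_\pm$ be the law of $\bar\xi$ given $\prod_l\xi_l=\pm1$. For even $R$ we have $\frac14(|R+2|+|R-2|-2|R|)=\one_{\{R=0\}}$. Averaging first over $\xi_1$ and $\xi_2$ therefore gives
\[
\Bigl|\E\Bigl[\Bigl|\sum_l\xi_l\Bigr|\prod_l\xi_l\Bigr]\Bigr|=\binom{2d-2}{d-1}4^{1-d}\ge\frac1{2\sqrt d}.
\]
So the means of $|\bar\xi|$ under $\mu_+$ and $\mu_-$ differ by at least $1/(2d^{3/2})$.

Now draw $\theta$ from $\mu_+^{\otimes k/2}$ or from $\mu_-^{\otimes k/2}$. The two means of $\dtv(p_\theta,u)=\frac\lambda k\sum_j|\theta_j|$ differ by at least $4\gamma$. Each variance is at most $\lambda^2/(4kd)=64\gamma^2d^2/k$, which is at most $\gamma^2/24$ for large $k$. Compare the protocol's estimate with the midpoint of the two means. By Chebyshev's inequality, this gives $D(T)\in\{\pm1\}$ with $\E_+D-\E_-D\ge1/2$.

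\emph{One round.} Alice publishes a uniform $j\in[k/2]$ and independent values $\theta_{j'}$, drawn from $\mu_+$ for $j'<j$ and from $\mu_-$ for $j'>j$. Let $q$ be $p_\theta$ with $\theta_j=0$, and let $h=\lambda(\one_{\{2j-1\}}-\one_{\{2j\}})$. She also publishes independent uniform labels $(L_i,S_i)\in[d]\times\{\pm1\}$ for the users.

Alice and Bob draw secret uniform vectors $a,b\in\{\pm1\}^d$ and run $\Pi$. If $S_i=1$, Alice plays user $i$ on a sample from $q(1+a_{L_i}h)$. Otherwise Bob plays that user, on a sample from $q(1+b_{L_i}h)$. Averaged over the labels, the inputs are independent samples from $p_\theta$, where $\theta_j$ is the average of the $2d$ signs in $(a,b)$. Write $a_*=\prod_la_l$ and $b_*=\prod_lb_l$. The sum over $j$ telescopes, and so
\begin{equation}\label{eq:vote}
\E[a_*b_*D(T)]=\frac12\cdot\frac{\E_+D-\E_-D}{k/2}\ge\frac1{2k}.
\end{equation}

Let $G_l=\{i:L_i=l\}$. At least $3d/4$ of these groups have size at most $N=4n/d$. Call such a group \emph{hidden} if $a_l\ne b_l$, which happens independently with probability $1/2$. Condition on $(j,\theta_{-j},L)$ and on which groups are hidden. Condition also on $a_l$, $b_l$, the signs $S_i$ and the inputs of all other groups. By Fact~\ref{fact:swap}, the $\ell$ hidden groups are then exactly as in Lemma~\ref{lem:xor}. Here $\E_q|h|=2\lambda/k$, so $K=256\gamma\eps d\sqrt n/k\le1/4$ for small $c$. Hence the correlation of $a_*$ with any estimable function of the round's transcript is at most
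\begin{equation}\label{eq:leak}
\E\,2^{-\ell}+\negl\le(3/4)^{3d/4}+\negl\le k^{-4}+\negl .
\end{equation}

\emph{Many rounds.} Alice picks a uniform sign $z$ as her output. The parties run an odd number $m=O(k^2)$ of independent rounds, and after each one Alice publishes $za_*$. Bob outputs the majority of the votes $za_*\cdot b_*D(T)$. His output is uniform, and by~\eqref{eq:vote} it equals $z$ with probability at least $0.99$ for suitable $m$. By~\eqref{eq:leak} and a hybrid argument over the rounds, an efficient guess $Y\in\{\pm1\}$ has $|\E[zY]|\le mk^{-4}+\negl$. This is at most $1/2$ when $k_0$ is large, so $Y$ errs with probability at least $1/4$. Theorem~\ref{thm:hol} applies with $\beta=1/100$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:ldp}}\label{app:ldp}

We combine Gaussian rounding, as in~\cite{Nes98}, with Levin's method of dividing work among scales (see~\cite{Gol17}). Take $\nu$ optimal in~\eqref{eq:minimax}, and let $M=\E_{v\sim\nu}\,vv^{\top}$. This matrix has unit diagonal. Draw $g\sim N(0,M)$ and let $f(x)=\operatorname{sign}g(x)$.

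Fix $p\in\cP$. Put $\Delta=\ip{f}{p-q}$, $\sigma^2=\E\ip{g}{p-q}^2\ge\rho$, and $Z=\ip{g}{p-q}/\sigma$. Since $\E[f(x)Z]=\sqrt{2/\pi}\,\E[g(x)Z]$, we have $\E[\Delta Z]=\sqrt{2/\pi}\,\sigma$.

For $j\ge0$ let $\tau_j=2^j\sqrt\rho/4$ and $\pi_j=\Pr[|\Delta|>\tau_j]$. Then $|\Delta|\le\tau_0+\sum_j\tau_j\one_{\{|\Delta|>\tau_j\}}$. H\"older's inequality and $\E Z^4=3$ give
\[
\sqrt{2\rho/\pi}\le\E|\Delta Z|\le\frac{\sqrt\rho}4\Bigl(1+3^{1/4}\sum_{j\ge0}2^j\pi_j^{3/4}\Bigr).
\]
So $\sum_j2^j\pi_j^{3/4}\ge1$. On the other hand, $\sum_j2^j(3^{-j}/20)^{3/4}<1$. Hence $\pi_j\ge3^{-j}/20$ for some $j$. This $j$ has $\tau_j<1$, because $|\Delta|\le\|p-q\|_1\le1$.

The test is as follows. For each $j$ with $\tau_j<1$, publicly draw $60\cdot3^j$ independent copies of $f$. For each copy, a fresh batch of $O((j+1)/(\eps\tau_j)^2)$ users reports $f(X_i)$ by randomized response. This estimates the mean of $f$ within $\tau_j/2$, except with probability $6^{-j}/1200$. Reject if some estimate at some level $j$ differs from $\ip{f}{q}$ by more than $\tau_j/2$.

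All estimates are accurate with probability at least $0.9$, and in that case $q$ is accepted. Under $p$, some copy at the level found above has $|\Delta|>\tau_j$ with probability at least $1-e^{-3}$. So $p$ is rejected with probability at least $0.9-e^{-3}>2/3$. The number of users is
\[
O\Bigl(\sum_{j\ge0}\frac{(j+1)(3/4)^j}{\eps^2\rho}\Bigr)=O\Bigl(\frac1{\eps^2\rho}\Bigr).
\]
This proves the lemma.\qed

\section{Proof of Lemma~\ref{lem:xor}}\label{app:xor}

For $0\le l\le\ell$, let $\Psi_l$ be the expectation of $a_1\cdots a_l\,A(S,T)$ over $a_1,\dots,a_l$ and over the signs of the groups $G_1,\dots,G_l$, which are drawn with $t_1=a_1,\dots,t_l=a_l$. Thus $\Psi_l$ is a function of $T$, the inputs of the first $l$ groups, and the signs of the remaining groups. It is estimable, with a single call to the algorithm for $A$. Let $V_l$ be the maximum of $\E\Psi_l^2$ over $t_{l+1},\dots,t_\ell\in[-1,1]$.

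We have $V_0\le1$, and the quantity to be bounded is $|\E\Psi_\ell|\le\sqrt{V_\ell}$. So it suffices to show that
\begin{equation}\label{eq:step}
V_l\le KV_{l-1}+\negl .
\end{equation}

Fix $l$ and $t_{l+1},\dots,t_\ell$. Write $\Psi(S)$ for $\Psi_{l-1}$ as a function of the signs of $G_l$. It depends on the inputs of $G_l$ only through $T$. Let $S^t$ and $\tilde S^{\sigma}$ be conditionally independent sign vectors on $G_l$, with means $t\,h(X_i)$ and $\sigma h(X_i)$. Expanding the square gives
\begin{equation}\label{eq:square}
\E\Psi_l^2=\frac14\sum_{\sigma=\pm1}\sigma\bigl(F_\sigma(1)-F_\sigma(-1)\bigr),
\qquad F_\sigma(t):=\E\bigl[\Psi(S^t)\Psi(\tilde S^\sigma)\bigr].
\end{equation}

Let $W$ consist of the inputs outside $G_l$ and the signs of the later groups. It is independent of the inputs of $G_l$ and of the coins of $\Pi$. Condition on $W$, and consider the protocol for the users of $G_l$ whose view is $(T,\tilde S^\sigma)$. Changing one input changes the probability of each value of $\tilde S^\sigma$ by a factor of at most $(1+\eps/3)/(1-\eps/3)\le e^\eps$. Applying~\eqref{eq:dp} for each fixed value of $\tilde S^\sigma$ shows that this protocol is $2\eps$-private.

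Apply~\eqref{eq:derivative} to this protocol and to the estimable function $\Psi(S)\Psi(\tilde S^\sigma)$, with $w$ empty, $\rho=(\E_q|h|)^2$ and $H=1/3$. Since $\sinh(2\eps)\sqrt{9/8}\le4\eps$, averaging over $W$ gives
\[
|F_\sigma'(t)|\le K\,\E\Bigl[|\Psi(\tilde S^\sigma)|\sqrt{\E[\Psi(S^t)^2\mid X,T,W]}\Bigr]+\negl\le KV_{l-1}+\negl .
\]
The last step is Cauchy--Schwarz and the definition of $V_{l-1}$. Integrating over $t\in[-1,1]$ and substituting in~\eqref{eq:square} proves~\eqref{eq:step}.\qed

\end{document}
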